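\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\SSS}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\lm}{\lambda}
\newcommand{\II}{\mathrm{II}}
\newcommand{\ess}{\operatorname{spec}_{\mathrm{ess}}}
\newcommand{\lapco}[1]{\Delta^{(#1)}_{\mathrm{co}}}
\newcommand{\nrm}[1]{\Vert #1\Vert}
\newcommand{\inn}[2]{\langle #1,#2\rangle}
\newcommand{\head}[1]{\par\medskip\noindent\textbf{#1}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\diam}{Diam}
\DeclareMathOperator{\Dom}{Dom}
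\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Essential spectrum on Ricci limit spaces]{The essential spectrum of the Hodge Laplacian on compact non-collapsed Ricci limit spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for $n\geq 6$, every closed subset of $[0,\infty)$ is the essential spectrum of the Hodge Laplacian on $k$-forms, for all $2\leq k\leq n-2$, on some compact non-collapsed Ricci limit space of dimension $n$. The space is homeomorphic to the sphere, is smooth away from one point, and is a limit of spheres of non-negative Ricci curvature. Hence the discreteness of the spectrum, known in degrees $0$ and $1$ on such limits and in all degrees on Alexandrov spaces, fails in higher degrees even when the topology is trivial. We also obtain counterexamples to the $L^2$ Poincar\'e lemma, to Weyl's law and to the de~Rham theorem. The proofs combine Perelman's surgery techniques with a gluing of local primitives, which identifies the resolvent up to a compact operator.
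\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec: intro}
On a closed Riemannian manifold, the Hodge Laplacian on differential $k$-forms,
\[
\Delta^{(k)}=d\delta+\delta d,
\]
has compact resolvent. Much of Hodge theory rests on this fact: the spectrum is discrete, the exterior derivative has closed range, and the harmonic forms make up a finite-dimensional space. Gigli~\cite{Gig18} extended the operator $\Delta^{(k)}$ and the de~Rham cohomology to $\mathrm{RCD}$ spaces, and in particular to Gromov--Hausdorff limits of manifolds with a lower Ricci curvature bound. A basic question about this theory is whether the resolvent remains compact when the space is compact and finite-dimensional.

The answer is positive in low degrees. For functions on Ricci limit spaces this is due to Cheeger and Colding~\cite{CC00}, and for $1$-forms to Honda~\cite{Hon18}; see~\cite{HZ25} for $\mathrm{RCD}(K,N)$ spaces. Honda~\cite{Hon26} has recently proved that the spectrum on $1$-forms is also continuous under non-collapsed convergence, a property which fails in higher degree~\cite{Hon17}. Under a lower \emph{sectional} curvature bound, the answer is now known to be positive in every degree. Lott~\cite{Lot18} proved the compactness of the resolvent on Alexandrov spaces under a local bi-Lipschitz hypothesis. This hypothesis has since been verified, and Tadman~\cite[Corollary~G]{Tad26} deduced that Gigli's operator has discrete spectrum on every compact Alexandrov space.

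For $k\geq2$ and a lower Ricci bound, one source of essential spectrum is easy to anticipate. Infinite topology can produce an infinite-dimensional kernel~\cite[Section~2.3]{Lot18}, and non-collapsed limits of infinite topological type were found by Menguy~\cite{Men00}. To our knowledge, it has remained open whether discreteness can fail when the limit is a topological manifold, whether the essential spectrum can contain an interval, and whether $d$ must have closed range. We answer these questions in dimensions $n\geq 6$.

\head{Notation.} By a \emph{non-collapsed limit of $n$-spheres} we mean a compact Gromov--Hausdorff limit of smooth metrics on $\SSS^n$ with $\Ric\geq0$ and volumes bounded away from zero. With its $n$-dimensional Hausdorff measure, such a limit is a non-collapsed $\mathrm{RCD}(0,n)$ space~\cite{DG18}. We write $g_m$ for the unit round metric on $\SSS^m$. The letter $C$ stands for a constant which may change from line to line.

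\smallskip
Our principal result says that the essential spectrum is subject to no restriction at all.

\begin{thm}\label{thm: main}
Let $n\geq6$ and let $E\subset[0,\infty)$ be closed. There is a non-collapsed limit of $n$-spheres $X$ with the following properties.
\begin{enumerate}
\item $X$ is homeomorphic to $\SSS^n$, and is a smooth Riemannian manifold away from one point $o$.
\item For every $k\in\{2,\dots,n-2\}$, the kernel of $\Delta^{(k)}$ is trivial and
\[
\ess\Delta^{(k)}=E.
\]
\end{enumerate}
\end{thm}

\begin{remark}
The range of degrees is optimal: the spectrum is discrete for $k=0,1$ by the results above, and hence for $k=n-1,n$ by Hodge duality. The conclusion does not depend on a choice of domain at $o$, because $d+\delta$ is essentially self-adjoint on $X\setminus\{o\}$ (Lemma~\ref{lem: esa}). One may also prescribe different sets in different degrees; see Theorem~\ref{thm: coexact}. Our construction does not cover the dimensions $4$ and $5$.
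\end{remark}

Theorem~\ref{thm: main} is a counterpart of the theorem of Hempel, Seco and Simon~\cite{HSS91} on the Neumann Laplacian of rough bounded domains. Their narrow passages are ruled out by a lower Ricci bound. In their place we use discs containing a long piece of a cone over $\SSS^p\times\SSS^q$, a degeneration familiar from B\"ohm's Einstein spheres~\cite{Boh98}. When $p>q$, the volume form of $\SSS^p$ is trapped near the vertex of the cone. We attach infinitely many such discs, at shrinking scales and with a summable loss of volume density, using the ideas of Perelman~\cite{Per97}. The length of each cone is then adjusted so that its disc contributes one prescribed approximate eigenvalue.

The same spaces show that two further classical statements fail.

\begin{thm}\label{thm: poincare weyl}
Let $n\geq6$.
\begin{enumerate}[(i)]
\item If $0\in E$, the space $X$ of Theorem~\ref{thm: main} can be chosen so that, for each $k\in\{3,\dots,n-2\}$ with $2k\neq n+1$, some closed $L^2$ form of degree $k$ has no $L^2$ primitive on any neighbourhood of $o$.
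\item Let $0<\Lambda_1\leq\Lambda_2\leq\cdots$ tend to infinity. If $E=\varnothing$, the space $X$ can be chosen so that the $j^{\text{th}}$ eigenvalue of $\Delta^{(2)}$ is at most $\Lambda_j$ for all $j$.
\end{enumerate}
\end{thm}

By the work of Cheeger~\cite{Che80}, a conical singularity can make the $L^2$-cohomology differ from the ordinary one by a finite-dimensional space. If the vertices of our cones are left singular, the discrepancy becomes infinite.

\begin{thm}\label{thm: derham}
Let $n\geq6$ and $2\leq k\leq \frac n2-1$. There is a non-collapsed limit of $n$-spheres $X^0$ whose \v{C}ech cohomology $\check H^k(X^0;\RR)$ vanishes, while Gigli's de~Rham cohomology $H^k_{\mathrm{dR}}(X^0)$ is infinite-dimensional.
\end{thm}

Section~\ref{sec: prelim} collects the analytic background and two tools for gluing metrics. In Section~\ref{sec: blocks} we construct the building blocks. In Section~\ref{sec: construction} we produce the trapped forms, assemble the limit spaces and prove Theorem~\ref{thm: derham}. The essential spectrum is computed in Section~\ref{sec: spectrum}, where Theorems~\ref{thm: main} and~\ref{thm: poincare weyl} are proved. One curvature computation is deferred to the Appendix.

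\section{Preliminaries}\label{sec: prelim}
Let $X$ be a non-collapsed limit of $n$-spheres, and suppose that an open subset $M\subset X$ of full measure is a smooth oriented Riemannian manifold. The $L^2$ forms on $X$ are then the usual $L^2$ forms on $M$. We denote their norm and inner product by $\nrm{\cdot}$ and $\inn\cdot\cdot$, and the compactly supported smooth forms by $\Omega^k_c(M)$.

In~\cite[Section~3.5]{Gig18}, the domain of $d$ is the closure of a class of test forms for the graph norm, and $H^k_{\mathrm{dR}}$ is the kernel of $d$ modulo the closure of its range. The operator $\Delta^{(k)}$ is associated with the closure of the quadratic form $\nrm{d\alpha}^2+\nrm{\delta\alpha}^2$ on test forms. We need only two features of these definitions: the elements of $\Omega^k_c(M)$ are test forms, and $d$ and $\delta$ agree on $M$ with the distributional operators.

Suppose that $D=d+\delta$ is essentially self-adjoint on $\Omega^*_c(M)$. Then $\Omega^k_c(M)$ is dense in the space of all $L^2$ forms with distributional $d\alpha,\delta\alpha\in L^2$, so Gigli's Laplacian is the square of the closure of $D$. Moreover, the minimal and maximal extensions of $d$ coincide~\cite{BL92}, and the Hodge star commutes with the Laplacian. Put
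\[
\mathcal H_k=(\ker d)^\perp\subset L^2\Omega^k(M),\qquad \lapco k=d^*d\big|_{\mathcal H_k}.
\]
The weak Hodge decomposition, the polar decomposition of $d$ and the Hodge star give the unitary equivalences
\begin{equation}\label{eq: hodge}
\Delta^{(k)}\simeq 0\big|_{\ker\Delta^{(k)}}\oplus\lapco{k-1}\oplus\lapco k,\qquad \lapco k\simeq\lapco{n-1-k}.
\end{equation}

Let $U$ be a compact Riemannian manifold with boundary. For a smooth exact form $\alpha$ on $U$, let $K_U\alpha$ be its primitive of least $L^2$-norm. By Hodge theory with absolute boundary conditions~\cite{Sch95}, $K_U\alpha$ is smooth and $K_U$ is a compact linear operator for the $L^2$-norms. If $tU$ denotes $U$ with all lengths multiplied by $t$, then $\nrm{K_{tU}}=t\nrm{K_U}$.

The cone over a closed manifold $(Y,\gamma)$ is $\mathcal C(\gamma)=((0,\infty)\times Y,\,dr^2+r^2\gamma)$. We abbreviate $\mathcal C(a^2g_m)$ to $\mathcal C_a$. An end of a manifold is a \emph{wide end}, respectively a \emph{tip}, of type $\mathcal C(\gamma)$ if it is isometric to $\{r\geq r_0\}$, respectively $\{0<r\leq r_0\}$, for some $r_0$. On an annulus $A=\{s\leq r\leq 2s\}\subset\mathcal C(\gamma)$, let $\chi(r)$ be a cutoff function equal to $1$ near one boundary component and to $0$ near the other, with $|d\chi|\leq 4/s$. By scaling,
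\begin{equation}\label{eq: cutoff}
\nrm{d(\chi K_A\alpha)}_{L^2(A)}\leq C\nrm{\alpha}_{L^2(A)}\qquad\text{for all exact }\alpha,
\end{equation}
with $C$ independent of $s$. For $\mathcal C_a$, the constant is uniform when $a$ ranges over a compact subset of $(0,1]$.

We turn to the gluing of metrics. Second fundamental forms are taken with respect to the outward normal, so that $\II>0$ for a Euclidean ball. Consider a boundary component whose metric $g_\partial$ is isometric to $\ell^2\gamma$ for some $\ell>0$. We call it
\[
\text{a \emph{$\gamma$-plug} if }\ \II>\ell^{-1}g_\partial,\qquad\text{a \emph{$\gamma$-socket} if }\ \II>-\ell^{-1}g_\partial.
\]
When $\gamma=a^2g_m$, we speak of $a$-plugs and $a$-sockets. Both conditions are open in $a$. A plug remains a plug if $a$ is decreased, and a socket remains a socket if $a$ is increased.

\begin{lem}[Perelman~\cite{Per97}; see also~\cite{BWW19}]\label{lem: perelman}
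Let two Riemannian manifolds be glued by an isometry between compact boundary components, near which both have $\Ric>0$. If the sum of the two second fundamental forms is positive definite, then the metric can be smoothed in an arbitrarily small neighbourhood of the common boundary, keeping $\Ric>0$ there.
\end{lem}

In particular, a $\gamma$-plug can be glued into a $\gamma$-socket after rescaling. The next lemma is a variant of the necks of Perelman~\cite{Per97} and of Colding--Naber~\cite{CN13}. It is proved in the Appendix.

\begin{lem}\label{lem: neck}
Let $m\geq2$, and let $(\gamma_\tau)_{\tau\in[0,1]}$ be a smooth path of metrics on $\SSS^m$ with constant total volume and $\Ric_{\gamma_\tau}>(m-1)\gamma_\tau$. For every $\nu\in(0,1)$, there is a metric with $\Ric>0$ on $\SSS^m\times[0,1]$ for which one boundary component is a $\gamma_0$-socket and the other is a $\nu^2\gamma_1$-plug.
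\end{lem}

We call such a manifold a \emph{neck}. The isometries implicit in Lemma~\ref{lem: neck} are isotopic to the identity. All the gluing maps below are therefore isotopic to the standard ones.

\section{Building blocks with non-negative Ricci curvature}\label{sec: blocks}
This section provides the two pieces from which our spaces are made. The first splits a round cone into two, at an arbitrarily small cost in the cone angle.

\begin{prop}\label{prop: pants}
Let $n\geq3$ and $0<a<b<1$. The complement of two points in $\RR^n$ carries a metric with $\Ric\geq0$ which has a wide end of type $\mathcal C_a$ at infinity and a tip of type $\mathcal C_b$ at each puncture.
\end{prop}

The second is a \emph{bubble} $B$, which connects a round cone to a cone over a product of spheres, together with a cap $Z$ for the latter.

\begin{prop}\label{prop: bubble}
Let $p,q\geq2$ and $n=p+q+1$. There are $a_0\in(0,1)$ and a metric $\gamma_{p,q}=c^2g_p+b^2g_q$ on $\SSS^p\times\SSS^q$ with the following properties.
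\begin{enumerate}[(i)]
\item $Z=\SSS^p\times\RR^{q+1}$ carries a complete metric $dr^2+f(r)^2g_p+h(r)^2g_q$ with $\Ric\geq0$ which agrees with $\mathcal C(\gamma_{p,q})$ for $r\geq1$.
\item For every $a\in(0,a_0]$, the complement $B$ of a standard $\SSS^p$ in $\RR^n$ carries a metric with $\Ric\geq0$ which has a wide end of type $\mathcal C_a$ at infinity and a tip of type $\mathcal C(\gamma_{p,q})$ along $\SSS^p$.
\end{enumerate}
For small $\eps$, replacing $\{r\leq\eps\}$ in the tip of $B$ by $\{r\leq \eps\}\subset\eps Z$ gives a manifold $B_\eps$ diffeomorphic to $\RR^n$.
\end{prop}

Both are cut out of an explicit version of Perelman's ambient sphere~\cite{Per97} (see also~\cite{Bur19}), which we describe first. Fix $m\geq2$ and $b\in(0,1)$. For $\eta\in(0,\frac12]$, put
\[
\kappa=b^{-\frac{2m}{(m-1)\eta}},\qquad\varphi(x)=(1+\kappa x^2)^{-\eta/2},\qquad H(x)=x\varphi(x),\qquad u(x)=\frac{\eta\kappa x^2}{1+\kappa x^2}.
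\]
Then $H'=(1-u)\varphi$. Hence, for $x\geq0$,
\begin{equation}\label{eq: H}
0<H'\leq1,\qquad H''\leq0,\qquad H\leq x,\qquad \frac{xH'}{H}=1-u\in[1-\eta,1].
\end{equation}
Also, $\varphi(x)\to b^{m/(m-1)}$ as $\eta\to0$, for each $x>0$.

Write the points of $\SSS^{m+1}$ as $(z_1,z_2,y)\in\RR\times\RR\times\RR^m$, and put $x=|y|$. Then $(z_1,z_2,x)$ ranges over the unit hemisphere $\SSS^2_+$. Since $H$ is odd with $H'(0)=1$, the warped product
\[
g^\eta=g_2+H(x)^2g_{m-1}
\]
is a smooth metric on $\SSS^{m+1}$. On the hemisphere we have $\nabla^2x=-xg_2$ and $|\nabla x|^2=1-x^2$. By~\eqref{eq: H}, the function $h=H(x)$ satisfies
\begin{equation}\label{eq: sec}
-\frac{\nabla^2h}{h}\geq(1-\eta)g_2,\qquad\frac{1-|\nabla h|^2}{h^2}\geq1.
\end{equation}
The sectional curvature of $g^\eta$ is therefore at least $1-\eta$. We call the circle $\{y=0\}$ the \emph{axis}.

\begin{lem}\label{lem: docking}
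Let $\rho\in(0,\frac\pi2)$ and $0<a<b\cos\rho$. For all small $\eta$, and every ball $\mathcal B$ of radius $\rho$ in $(\SSS^{m+1},g^\eta)$ centred on the axis, the following hold.
\begin{enumerate}[(i)]
\item A neck can be glued to the complement of $\mathcal B$ so that the new boundary is a $b$-socket.
\item A neck can be glued to $\overline{\mathcal B}$ so that the new boundary is an $a$-plug.
\end{enumerate}
\end{lem}

\begin{proof}
In polar coordinates $(\rho,\theta)$ on $\SSS^2_+$ about the centre, $x=\sin\rho\sin\theta$. The metric of $\partial\mathcal B$ is $\sin^2\!\rho\;\gamma_1$, where
\[
\gamma_\tau=d\theta^2+\sin^2\!\theta\;\varphi(\sin\rho\sin\theta)^{2\tau}g_{m-1},\qquad\tau\in[0,1].
\]
Its principal curvatures with respect to $\partial_\rho$ are $\cot\rho$ and $(1-u)\cot\rho$. Thus $\partial\mathcal B$ is a $c_1^2\gamma_1$-socket of the complement when $c_1>\cos\rho$, and a $c_1^2\gamma_1$-plug of the ball when $c_1<(1-\eta)\cos\rho$.

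The metric $\gamma_\tau$ has the same form as $g^\eta$, with a half circle as base and with $(\kappa\sin^2\rho,\tau\eta)$ in place of $(\kappa,\eta)$. So its sectional curvature is at least $1-\eta$. The function
\[
V(\tau)=\big(\vol(\gamma_\tau)/\vol(g_m)\big)^{1/m}
\]
is non-increasing, with $V(0)=1$. By dominated convergence, $V(1)\to b$ as $\eta\to0$. Consequently, for fixed $c_2\in(0,1)$ and small $\eta$, the path
\begin{equation}\label{eq: path}
c_2^2\,\big(V(1)/V(\tau)\big)^2\gamma_\tau
\end{equation}
has constant volume and sectional curvature greater than $1$. It joins the round metric of radius $c_2V(1)$ to $c_2^2\gamma_1$.

For (i), fix $\cos\rho<c_1<c_2<1$, and apply Lemma~\ref{lem: neck} to~\eqref{eq: path} with $\nu=c_1/c_2$. The plug of this neck fits into $\partial\mathcal B$. Its socket is a $b$-socket, since $c_2V(1)<b$ for small $\eta$. For (ii), fix $c_1=c_2\in(a/b,\cos\rho)$, and use the reversed path with $\nu=a/(c_2V(1))$, which is less than $1$ for small $\eta$.
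\end{proof}

Round plugs and sockets can be completed to exact cones. Indeed, if $f$ is concave and $0<f'<1$, then $dr^2+f^2g_m$ has $\Ric\geq0$, with strict inequality where $f''<0$. An $a$-plug is also an $a'$-plug for some $a'\in(a,1)$. We glue to it such a metric on $[1,\infty)\times\SSS^m$, with $f'(1)<a'$, $f''(1)<0$ and $f'=a$ for large $r$. This creates a wide end of type $\mathcal C_a$. Similarly, a $b$-socket is a $b'$-socket for some $b'<b$. We glue to it such a metric on $(0,1]\times\SSS^m$, with $f=br$ near $0$, $f'(1)>b'$ and $f''(1)<0$. This creates a tip of type $\mathcal C_b$.

\head{Proof of Proposition~\ref{prop: pants}.} Take $m=n-1$, and choose $\rho$ with $a<b\cos\rho$. From a ball of radius $\rho$ centred on the axis, remove two disjoint interior balls of radius $\rho/4$, also centred on the axis. Apply Lemma~\ref{lem: docking}(ii) to the outer boundary and Lemma~\ref{lem: docking}(i) to the two inner ones. Then complete all three to cones. \qed

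\medskip
For the bubble, recall that the Ricci tensor of $dr^2+f^2g_p+h^2g_q$ has the eigenvalues
\begin{equation}\label{eq: ricci}
\begin{gathered}
\mathcal R_0=-p\frac{f''}f-q\frac{h''}h,\qquad
\mathcal R_f=-\frac{f''}f+(p-1)\frac{1-f'^2}{f^2}-q\frac{f'h'}{fh},\\
\mathcal R_h=-\frac{h''}h+(q-1)\frac{1-h'^2}{h^2}-p\frac{f'h'}{fh}.
\end{gathered}
\end{equation}

\head{Proof of Proposition~\ref{prop: bubble}.} We choose $b$ small first, and then $c$ small depending on $b$.

\emph{Step 1: the cap.} Let $h(s)$, $s\geq0$, be smooth and concave, with $h=\sin s$ on $[0,\frac\pi4]$ and $h'=b$ on $[1,\infty)$. Define $s_0$ by $h=b(s+s_0)$ for $s\geq1$. Then $h\leq b(s+s_0)$ everywhere, and $s_0\geq1/(2b)$ for small $b$. Fix a smooth convex function $G$, independent of $b$ and $c$, which is constant near $0$ and equal to $s$ for $s\geq\frac\pi4$. Put $f=c(s_0+G)$. This defines a smooth metric on $\SSS^p\times\RR^{q+1}$.

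On $[0,\frac\pi4]$, both $\mathcal R_0$ and $\mathcal R_h$ are at least $q-C/s_0$. On $[\frac\pi4,\infty)$, we have $\mathcal R_0\geq0$ and $h^2\mathcal R_h\geq\frac12-pb$. Fix $b$ so small that these bounds are non-negative and $(p+1)b^2\leq 1$. Next, $f^2\mathcal R_f$ equals $p-1$ minus $c^2$ times a bounded function which does not depend on $c$. Hence $\mathcal R_f>0$ for small $c$. In the variable $r=s+s_0$, the metric is $\mathcal C(\gamma_{p,q})$ for $s\geq1$. A rescaling gives (i).

\emph{Step 2: a disc containing a conical stratum.} Consider $(\SSS^{q+1},g^\eta)$, with $m=q$ and with $b$ as above. Remove the ball $\mathcal B$ of radius $\frac1{10}$ about the point $(2^{-1/2},2^{-1/2},0)$ of the axis. Using Lemma~\ref{lem: docking}(i), replace it by a neck and a tip $\{0<r\leq r_0\}$ of type $\mathcal C_b$. Let $(Q,g_Q)$ be the half $\{z_1\geq0\}$ of the resulting manifold.

Put $\zeta=\arcsin z_1$. On $\{0\leq \zeta\leq\frac1{10}\}$, the metric is still $g^\eta$, and $\zeta$ is the distance to $\partial Q$. It is concave there, since its Hessian has the eigenvalues $0$, $-\tan\zeta$ and $-(1-u)\tan\zeta$.

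Let $G_1$ be a smooth concave function on $[0,r_0]$, equal to $r$ near $0$ and constant near $r_0$. Decrease $c$ so that $F_0=cG_1(r_0)\leq\frac1{20}$ and $(q+1)c^2\leq 1$. Choose a smooth concave function $F(\zeta)$, equal to $\sin\zeta$ near $0$ and to $F_0$ for $\zeta\geq\frac1{10}$. Regard it as a function on $Q$, equal to $F_0$ on the modified part, and consider
\[
g_Q+F^2g_p\qquad\text{on }Q\times\SSS^p.
\]
Since $g^\eta$ is even in $z_1$, this metric closes up smoothly along $\partial Q$. The underlying manifold is $\SSS^n\subset\RR^{p+1}\times\RR\times\RR^q$ minus a standard $\SSS^p$. The Ricci tensor has no mixed terms. Its horizontal part and its vertical eigenvalue are
\[
\Ric_Q-p\frac{\nabla^2F}F\qquad\text{and}\qquad-\frac{\tr\nabla^2F}F+(p-1)\frac{1-F'^2}{F^2}.
\]
Here $\nabla^2F\leq0$, and $(1-F'^2)/F^2$ has a positive lower bound. So $\Ric\geq0$, with strict inequality away from the modified part. Let $W$ be the half $\{z_2\geq0\}$. It is an $n$-disc minus an interior $\SSS^p$. Its boundary avoids the modified part, and is totally geodesic by symmetry.

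\emph{Step 3: the tip.} Near the missing $\SSS^p$, the metric is $dr^2+F_0^2g_p+b^2r^2g_q$. Replace $F_0$ by $f=cG_1(r)$. We have $0\leq G_1'\leq1$ and $rG_1'\leq G_1\leq r$. With $h=br$, formula~\eqref{eq: ricci} gives
\[
\mathcal R_0\geq0,\qquad f^2\mathcal R_f\geq1-(q+1)c^2\geq0,\qquad h^2\mathcal R_h\geq1-(p+1)b^2\geq0.
\]
Now $W$ has a tip of type $\mathcal C(\gamma_{p,q})$.

\emph{Step 4: the wide end.} The metric of $\partial W$ is
\[
g_\partial=ds^2+f^2g_p+h^2g_{q-1},\qquad f=F(\tfrac\pi2-s),\quad h=H(\sin s),\quad s\in[0,\tfrac\pi2].
\]
By~\eqref{eq: H}, $-h''\geq h/2$ and $0\leq h'\leq1$. The function $f$ is concave, non-increasing, and equal to $\cos s$ near $\frac\pi2$. By~\eqref{eq: ricci}, with $q-1$ in place of $q$, these properties imply $\Ric>0$. They persist, as do the smoothness conditions at the endpoints, under linear interpolation between $(f,h)$ and $(\cos s,\sin s)$. So $g_\partial$ is joined to a round metric through metrics with $\Ric>0$, which we normalise to have constant volume. After multiplication by a small constant $c_1^2$, this path satisfies the hypotheses of Lemma~\ref{lem: neck}.

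Take a function $\psi$ supported near $\partial W$, which vanishes on $\partial W$ and has outward derivative $1$ there. For small $\eps_1>0$, multiplying the metric by $e^{2\eps_1\psi}$ preserves $\Ric>0$ near $\partial W$ and gives $\II=\eps_1g_\partial$. If $c_1<\eps_1$, then $\partial W$ is a $c_1^2g_\partial$-plug. Gluing on a neck turns it into an $a_0$-plug for some $a_0\in(0,1)$. This is an $a$-plug for all $a\leq a_0$, and we complete it to a wide end.

Finally, inserting the cap amounts to putting back $\mathcal B\times\SSS^p$. Hence $B_\eps$ is diffeomorphic to $\RR^n$.\qed

\section{Construction of the limit spaces}\label{sec: construction}
We first show that a small bubble can be tuned to carry any prescribed approximate eigenvalue, and then assemble infinitely many bubbles. From now on,
\begin{equation}\label{eq: pq}
n\geq6,\qquad \tfrac n2\leq p\leq n-3,\qquad q=n-1-p,
\end{equation}
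so that $2\leq q<p$. Let $\om$ and $\om'$ be the pullbacks of the volume forms of $g_p$ and $g_q$ to the cone $\mathcal C(\gamma_{p,q})$ or to $Z$. On the cone,
\begin{equation}\label{eq: norms}
\int_{s\leq r\leq1}|\om|^2=C\int_s^1r^{q-p}\,dr,\qquad\int_{s\leq r\leq1}|\om'|^2=C\int_s^1r^{p-q}\,dr.
\end{equation}
Thus $\om'$ is square integrable near the vertex, and $\om$ is not.

\begin{lem}\label{lem: pair}
Let $\vartheta\in(0,\frac14]$. There are a smooth $p$-form $v$ and a smooth coclosed $(p+1)$-form $\sigma$ on $B$, both vanishing near infinity, such that $v=\om$ and $\sigma=A\star\om'$ near the vertex for some $A\in\RR$, and
\[
dv\neq0,\qquad\nrm{dv-\sigma}\leq\vartheta\nrm{dv}.
\]
\end{lem}

\begin{proof}
Let $\mathcal V$ be the affine space of smooth $p$-forms which equal $\om$ near the vertex and vanish near infinity. Let $\xi$ be the element of least norm in the $L^2$-closure of $d\mathcal V$. It is closed and orthogonal to $d\Omega^p_c(B)$. Hence it is also coclosed, and smooth.

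We claim that $\xi\neq0$. The group $H^q(\RR^n\setminus\SSS^p)$ has a class with non-zero period on the linking sphere $\SSS^q$. The $q^{\text{th}}$ cohomology of the tip is spanned by $\om'$, and that of the wide end is zero. So there is a closed $q$-form $\tau_0$ equal to $\om'$ near the vertex and to $0$ near infinity. It is square integrable. By Stokes' theorem, $|\int_Bdv\wedge\tau_0|=\vol(g_p)\vol(g_q)$ for every $v\in\mathcal V$, which proves the claim.

The form $\star\xi$ is closed and square integrable. For a suitable constant $A'$, the form $\star\xi-A'\om'$ is exact on the tip. Cut it off on $\{s\leq r\leq2s\}$ by means of~\eqref{eq: cutoff}, and cut off $\star\xi$ in the same way on a distant annulus of the wide end. We obtain a smooth closed form $\tau$, equal to $A'\om'$ near the vertex and to $0$ near infinity. As the two annuli move out into the ends, $\nrm{\tau-\star\xi}\to0$. It remains to take $\sigma=\star^{-1}\tau$, and $v\in\mathcal V$ with $dv$ close to $\xi$.
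\end{proof}

The conclusion of the lemma is invariant under scaling. Given $\vartheta$, we rescale $B$ so that its tip contains $\{r\leq2\}$, and so that $v=\om$ and $\sigma=A\star\om'$ there.

\begin{prop}\label{prop: mode}
Let $\vartheta$ and $B$ be as above, and let $\lm>0$. For all small $t>0$, there is an $\eps\in(0,\frac12)$ with the following property. On $tB_\eps$, let $w$ be the positive multiple of unit norm of $\mathbf 1_{\{r\leq t\}}\,\om$, where $\{r\leq t\}$ is the region containing the cap. Then there are a smooth $p$-form $v$ and a Lipschitz $(p+1)$-form $\sigma$ such that
\begin{equation}\label{eq: mode}
\delta\sigma=\lm w,\quad\inn vw=1,\quad\nrm{v-w}\leq\vartheta,\quad\nrm{dv}^2\leq2\lm,\quad\nrm{dv-\sigma}\leq3\vartheta\sqrt\lm.
\end{equation}
Outside $\{r\leq t\}$, they are constant multiples of the forms of Lemma~\ref{lem: pair}. In particular, they have compact support.
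\end{prop}

\begin{proof}
We work first on $B_\eps$. Extend $v$ over the cap by $\om$, and put $w_\eps=\mathbf 1_{\{r\leq1\}}\om$. The norm $\nrm{w_\eps}$ is continuous in $\eps$, and by~\eqref{eq: norms} it tends to infinity as $\eps\to0$. The norms $\nrm{v-w_\eps}$ and $\nrm{dv}$ do not depend on $\eps$.

Define $\sigma_\eps$ to be $\sigma$ outside $\{r\leq1\}$ and $A\Phi\star\om'$ inside, where
\[
\Phi(s)=\nrm{w_\eps}^{-2}\int_{r\leq s}|\om|^2.
\]
The function $\Phi$ equals $1$ at $r=1$, and vanishes to order $q+1$ where $\SSS^q$ collapses. So $\sigma_\eps$ is Lipschitz. For the metric $dr^2+f^2g_p+h^2g_q$, we have $\star\om=\pm h^qf^{-p}\,dr\wedge\om'$, while $\Phi'$ is a constant multiple of $h^qf^{-p}$. Therefore $\delta\sigma_\eps=\mu(\eps)w_\eps$ for a constant $\mu(\eps)$. Since $dv=0$ on $\{r\leq1\}$, pairing with $v$ gives
\[
\mu(\eps)\nrm{w_\eps}^2=\inn{dv}{\sigma}\geq(1-\vartheta)\nrm{dv}^2.
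\]
The middle term is independent of $\eps$. Hence $\mu$ is positive and continuous, and tends to $0$ with $\eps$.

On the conical part $\{\eps\leq r\leq 1\}$, we have $|\sigma_\eps|\leq|\sigma|$. On $\{r\leq\eps\}$, the function $\Phi$ is bounded by the scale-invariant function $\Phi/\Phi(\eps)$, so the integral of $|\sigma_\eps|^2$ there is $O(\eps^{n-2q})$. It follows that, for all $\eps$ below some $\eps_0<\frac12$,
\[
\nrm{dv-\sigma_\eps}\leq2\vartheta\nrm{dv},\qquad\nrm{v-w_\eps}\leq\vartheta\nrm{w_\eps}.
\]
Scaling the metric by $t$ preserves these inequalities and replaces $\mu$ by $t^{-2}\mu$. For small $t$, the intermediate value theorem provides $\eps<\eps_0$ with $\mu(\eps)=\lm t^2$. Divide the three forms by the norm of $w_\eps$ on $tB_\eps$. Then $\lm=\inn{dv}{\sigma}\geq\frac12\nrm{dv}^2$, and~\eqref{eq: mode} follows.
\end{proof}

Now let $(p_j,\lm_j)_{j\geq1}$ be any sequence with $p_j$ as in~\eqref{eq: pq} and $\lm_j>0$. Put $\vartheta_j=2^{-j-1}$. Let $a_*$ be the least of the finitely many constants $a_0$ of Proposition~\ref{prop: bubble}, and choose
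\[
a_*/2\leq a_1<a_2<\cdots<a_*.
\]
Let $B_j$ be a bubble with $p=p_j$ and with a wide end of type $\mathcal C_{a_{j+1}}$, normalised as above for $\vartheta=\vartheta_j$. Take a large multiple of the manifold of Proposition~\ref{prop: pants}, with $(a,b)=(a_j,a_{j+1})$. Insert $B_j$ into one of its tips by identifying conical annuli, beyond the supports of the forms of Lemma~\ref{lem: pair}.

The result has three ends: a wide end $\{r\geq R_j\}$ of type $\mathcal C_{a_j}$, a tip $\{r\leq2\rho_j\}$ of type $\mathcal C_{a_{j+1}}$, and the tip $\{r\leq2\}$ of the bubble. Let $V_j$ be the compact manifold obtained by truncating them at $r=2R_j$, $r=\rho_j$ and $r=1$, respectively. For $V_0$, take the disc $\{r\geq1\}$ in a metric $dr^2+f^2g_{n-1}$, where $f$ is concave, equals $a_1r$ for $r\leq2$, and closes up smoothly at its second zero. Put $t_0=\rho_0=1$.

Choose $t_1,t_2,\dots$ successively, so small that the following hold, where $r_j^-=t_jR_j$ and $r_j^+=t_{j-1}\rho_{j-1}$.
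\begin{enumerate}[(a)]
\item Proposition~\ref{prop: mode} applies to $B_j$, $\lm_j$ and $t_j$. It yields a number $\eps_j$ and forms $v_j,\sigma_j,w_j$.
\item $t_j\big(1+\rho_j+\diam V_j+\nrm{K_{V_j}}\big)\leq2^{-j}$ in every degree.
\item $8r_j^-\leq(r_j^+)^5$.
\end{enumerate}
Let $Z_j$ be the cap belonging to $B_j$, and set
\[
L_j=\{r_j^-\leq r\leq2r_j^+\}\subset\mathcal C_{a_j},\qquad N_j=\{r\leq2t_j\}\subset t_j\eps_jZ_j.
\]
We call the manifolds $t_jV_j$, $L_j$ and $N_j$ the \emph{pieces}. Glue them along their common conical annuli, so that $L_j$ joins $t_{j-1}V_{j-1}$ to $t_jV_j$, and $N_j$ closes the bubble of $t_jV_j$. All the overlaps have the form $\{s\leq r\leq2s\}$, and they are pairwise disjoint.

We obtain a smooth manifold $M$ with $\Ric\geq0$. Each $t_jV_j\cup N_j$ is diffeomorphic to $\SSS^{n-1}\times[0,1]$, so $M$ is diffeomorphic to $\RR^n$. By (b), the sphere $\{r=r_j^+\}\subset L_j$ and the non-compact region beyond it have diameter at most $C2^{-j}$. The completion of $M$ is therefore its one-point compactification
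\[
X=M\cup\{o\},
\]
which is homeomorphic to $\SSS^n$.

Replace the region beyond $\{r=r_j^+\}$ by a rotationally symmetric disc with concave warping function. This gives a smooth metric on $\SSS^n$ with $\Ric\geq0$ and volume at least $\vol(V_0)$, at Gromov--Hausdorff distance at most $C2^{-j}$ from $X$. Hence $X$ is a non-collapsed limit of $n$-spheres. The forms $v_j,\sigma_j,w_j$ extend by zero to $M$ and satisfy~\eqref{eq: mode}. Their supports are disjoint for different $j$, and converge to $o$.

\head{Proof of Theorem~\ref{thm: derham}.} Carry out the construction with $p_j=p=n-1-k$ for all $j$, so that $q=k$, but keep the tips of the bubbles instead of inserting the caps. Let $X^0$ be the completion. It is a non-collapsed limit of $n$-spheres, as one sees by stopping at stage $j$ and capping the finitely many remaining tips at a very small scale.

There is a continuous surjection $\SSS^n\to X^0$ whose fibres are points or $p$-spheres. By the Vietoris--Begle theorem, it induces an isomorphism on \v{C}ech cohomology in degrees less than $p$. Hence $\check H^k(X^0;\RR)=0$.

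Let $v_j,\sigma_j$ now denote the forms of Lemma~\ref{lem: pair} on the $j^{\text{th}}$ bubble. The $k$-form $\star\sigma_j$ is closed, and is a multiple of $\om'$ near the vertex. Since $p-q\geq1$, there are cutoff functions $\chi(r)$ which vanish near $0$ and tend to $1$, with $\int|\chi'|^2r^{p-q}\,dr\to0$. By~\eqref{eq: norms}, $\star\sigma_j$ is thus a limit of compactly supported smooth forms in the graph norm of $d$. So it defines a class in $H^k_{\mathrm{dR}}(X^0)$.

The form $dv_i$ is smooth, closed and compactly supported in the smooth part. The continuous functional $\alpha\mapsto\int dv_i\wedge\alpha$ therefore vanishes on the closure of the range of $d$. Its value on $\star\sigma_j$ is $\inn{dv_i}{\sigma_j}$, which is non-zero exactly when $i=j$. The classes of the $\star\sigma_j$ are thus linearly independent.\qed

\section{The essential spectrum of the limit spaces}\label{sec: spectrum}
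Let $X=M\cup\{o\}$ be the space associated with a sequence $(p_j,\lm_j)$. For each $k$, let $E_k$ be the set of finite limits of subsequences of $(\lm_j)_{j:\,p_j=k}$. Our goal in this section is the following more precise form of Theorem~\ref{thm: main}.

\begin{thm}\label{thm: coexact}
For every integer $k$ with $\frac{n-1}2\leq k\leq n-2$,
\[
\ess\lapco k=\ess\lapco{n-1-k}=E_k.
\]
\end{thm}

The forms $w_j$ are almost eigenvectors of the resolvent, so the main task is to show that nothing else contributes. We do this by solving $d\beta=\alpha$ on each piece and gluing the solutions. The obstruction to gluing is one number for each bubble, and it is absorbed by a multiple of $w_j$. First we settle the question of domains, which is the purpose of condition (c).

\begin{lem}\label{lem: esa}
The operator $D=d+\delta$ is essentially self-adjoint on $\Omega^*_c(M)$. Moreover, $\ker\Delta^{(k)}=0$ for $2\leq k\leq n-2$.
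\end{lem}

\begin{proof}
The cone $\mathcal C_{a_j}$ has non-negative curvature operator. For an $H^1$ form $\beta$ on $L_j$ which vanishes on the boundary, the Bochner formula~\cite{GM75} and the inequalities of Kato and Hardy give
\begin{equation}\label{eq: hardy}
\nrm{D\beta}\geq\nrm{\nabla\beta}\geq\tfrac{n-2}2\nrm{\beta/r}\geq2\nrm{\beta/r}.
\end{equation}
Let $\alpha$ and $D\alpha$ be square integrable, so that $\alpha\in H^1_{\mathrm{loc}}$. Write $r_\pm=r_j^\pm$. On $[2r_-,r_+]$, put
\[
\psi(r)=\min\big\{1,\ r_-^{-1/2}r^{3/2},\ r_+^{5/2}r^{-3/2}\big\},
\]
and extend $\psi$ linearly so that it vanishes at $r_-$ and at $2r_+$. Then $|\psi'|\leq\frac32\psi/r+3$. Applying~\eqref{eq: hardy} to $\psi\alpha$, we get
\[
\tfrac12\nrm{\psi\alpha/r}\leq\nrm{D\alpha}_{L^2(L_j)}+3\nrm{\alpha}_{L^2(L_j)},
\]
and the right-hand side tends to $0$ as $j\to\infty$. By (c), $\psi=1$ on $[r_-^{1/3},2r_-^{1/3}]$. Let $\chi_j$ be a compactly supported cutoff function on $M$ which passes from $0$ to $1$ on this annulus, with $|d\chi_j|\leq C/r$. Then $\nrm{\,|d\chi_j|\,\alpha}\to0$, so $\chi_j\alpha\to\alpha$ in the graph norm of $D$. Mollification gives the first assertion.

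Now let $\alpha\in\ker\Delta^{(k)}$, with $2\leq k\leq n-2$. It is smooth and closed, hence exact on the round annuli $\{r_j^+\leq r\leq2r_j^+\}$. By~\eqref{eq: cutoff}, it is an $L^2$-limit of closed forms with compact support. These lie in $d\Omega^{k-1}_c(M)$, because $H^k_c(\RR^n)=0$. As $\alpha$ is coclosed, it vanishes.
\end{proof}

In particular, \eqref{eq: hodge} holds on $X$. Next we bound the local primitives independently of the lengths of the cones, by the radial homotopy of Cheeger~\cite{Che80}.

\begin{lem}\label{lem: cone}
Let $2k>n-2$ and $0<\eps\leq\frac12$. Let $U$ be either $\{\eps\leq r\leq2\}\subset\mathcal C_a$, with $a\in[a_*/2,a_*]$, or $\{r\leq2\}\subset\eps Z$. On exact $(k+1)$-forms, $\nrm{K_U}\leq C$, with $C$ independent of $\eps$ and $a$.
\end{lem}

\begin{proof}
Let $\alpha$ be exact, and let $U'=U\cap\{r\leq2\eps\}$. By scaling, $\beta_1=K_{U'}\alpha$ satisfies $\nrm{\beta_1}\leq C\eps\nrm\alpha$. Take a cutoff function $\chi$ equal to $1$ for $r\leq\frac43\eps$ and to $0$ for $r\geq\frac53\eps$, with $|d\chi|\leq C/\eps$. The form $\alpha'=\alpha-d(\chi\beta_1)$ is closed and vanishes for $r\leq\frac43\eps$, and $\nrm{\alpha'}\leq C\nrm\alpha$.

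Write $\alpha'=dr\wedge\alpha_1(r)+\alpha_2(r)$, with $\alpha_1(r)$ and $\alpha_2(r)$ forms on the cross-section $Y$. Then $\beta_2(r)=\int_\eps^r\alpha_1(s)\,ds$, extended by zero to $r\leq\eps$, is a primitive of $\alpha'$. Since $2k+2-n>0$, the one-dimensional Hardy inequality gives
\[
\nrm{\beta_2/r}^2=\int_\eps^2r^{n-3-2k}\nrm{\beta_2(r)}^2_{L^2(Y)}\,dr\leq\frac{4}{(2k+2-n)^2}\int_\eps^2r^{n-1-2k}\nrm{\alpha_1(r)}^2_{L^2(Y)}\,dr\leq4\nrm{\alpha'}^2.
\]
So $\chi\beta_1+\beta_2$ is a primitive of $\alpha$ of norm at most $C\nrm\alpha$.
\end{proof}

Fix $k$ as in Theorem~\ref{thm: coexact}. If $p_j=k$, then $w_j=\lm_j^{-1}d^*\sigma_j$ belongs to $\mathcal H_k$, and these forms are orthonormal. Let $P$ be the orthogonal projection onto their closed span, and $\Pi$ the orthogonal projection onto $\mathcal H_k$. The next statement is an operator version, for an infinite cover, of the gluing argument of McGowan~\cite{McG93} and Gentile--Pagliara~\cite{GP95}.

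\begin{prop}\label{prop: gluing}
There is a compact operator $S$, from the $L^2$-closure of $d\Omega^k_c(M)$ to $L^2\Omega^k(M)$, such that
\[
(1-P)\Pi\phi=(1-P)\Pi S\,d\phi\qquad\text{for all }\phi\in\Dom(d)\subset L^2\Omega^k(M).
\]
\end{prop}

\begin{proof}
Let $\phi\in\Omega^k_c(M)$ and $\alpha=d\phi$. On each piece $U$, put $\beta_U=K_U(\alpha|_U)$. Only finitely many of these forms are non-zero.

Consider an overlap $A=\{s\leq r\leq2s\}$. It lies in an outer piece $U^+$, which continues to $r>2s$, and an inner piece $U^-$, which continues to $r<s$. The cross-section of $A$ is $\SSS^{n-1}$ or $\SSS^p\times\SSS^q$, and $q<k<n-1$. So $H^k(A)=0$, unless $U^-=N_j$ with $p_j=k$. In that case $H^k(A)$ is spanned by $\om$, and $\om$ is orthogonal to the exact forms on $A$, by Stokes' theorem on the factor $\SSS^p$. We may therefore write the closed form $\beta_{U^-}-\beta_{U^+}$ as an orthogonal sum
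\[
\beta_{U^-}-\beta_{U^+}=c_A\,\om+e_A,
\]
where $e_A$ is exact, and the first term is present only in the exceptional case.

Let $\chi_A$ be a cutoff function as in~\eqref{eq: cutoff}, equal to $1$ near $r=s$. Define
\[
S\alpha=\begin{cases}\beta_{U^+}+d(\chi_AK_Ae_A)&\text{on each overlap }A,\\ \beta_U&\text{on the rest of each piece }U.\end{cases}
\]
This is linear in $\alpha$, and~\eqref{eq: cutoff} gives
\[
\nrm{S\alpha}^2\leq C\sum_U\nrm{K_U(\alpha|_U)}^2.
\]
Each $K_U$ is compact. By (b) and Lemma~\ref{lem: cone}, the norms of $K_{t_jV_j}$, $K_{L_j}$ and $K_{N_j}$ are at most $C2^{-j}$. The direct sum $\bigoplus_UK_U$ is therefore compact. As every point lies in at most two pieces, $S$ extends to a compact operator.

Near $r=2s$, the form $S\alpha|_A$ equals $\beta_{U^+}$. Near $r=s$, it equals $\beta_{U^-}-c_A\om$. Since $N_j$ contains only one overlap, the form
\[
\beta=S\alpha-\sum_{A\text{ exceptional}}c_A\,\mathbf 1_{U^-\setminus A}\,\om
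\]
is smooth and compactly supported, and $d\beta=\alpha$. Hence $\Pi\phi=\Pi\beta$. The sum is a finite linear combination of the $w_j$ with $p_j=k$, so it is annihilated by $(1-P)\Pi$. This proves the identity on $\Omega^k_c(M)$, which is dense in $\Dom(d)$ for the graph norm.
\end{proof}

\head{Proof of Theorem~\ref{thm: coexact}.} Let $T=(1+\lapco k)^{-1}$, acting on $\mathcal H_k$. The operator $dT$ is bounded. By Proposition~\ref{prop: gluing},
\begin{equation}\label{eq: compact}
(1-P)T=(1-P)\Pi S\,dT\quad\text{is compact.}
\end{equation}
Let $p_j=k$, and put $\phi=\Pi v_j-(1+\lm_j)Tw_j$. Using the definition of $T$ and the identity $\delta\sigma_j=\lm_jw_j$, we find
\begin{align*}
\nrm{d\phi}^2+\nrm\phi^2&=\inn{dv_j}{d\phi}+\inn{v_j}\phi-(1+\lm_j)\inn{w_j}\phi\\
&=\inn{dv_j-\sigma_j}{d\phi}+\inn{v_j-w_j}\phi.
\end{align*}
By~\eqref{eq: mode}, $\nrm\phi\leq(3\sqrt{\lm_j}+1)\vartheta_j$. Since also $\nrm{\Pi v_j-w_j}\leq\vartheta_j$, it follows that
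\[
\Big\Vert Tw_j-\frac{w_j}{1+\lm_j}\Big\Vert\leq\frac{3\sqrt{\lm_j}+2}{1+\lm_j}\,\vartheta_j\leq4\vartheta_j.
\]
Consequently, $TP$ differs by a Hilbert--Schmidt operator from the self-adjoint operator
\[
T_0=\sum_{j:\,p_j=k}\frac{\inn{\cdot}{w_j}}{1+\lm_j}\,w_j.
\]
The same is true of its adjoint $PT$. Together with~\eqref{eq: compact}, this shows that $T-T_0$ is compact. By Weyl's theorem,
\[
\ess T\setminus\{0\}=\ess T_0\setminus\{0\}=\{(1+\lm)^{-1}:\lm\in E_k\}.
\]
This means that $\ess\lapco k=E_k$. The other equality follows from~\eqref{eq: hodge}.\qed

\head{Proof of Theorem~\ref{thm: main}.} Choose $(p_j,\lm_j)$ so that $E_p=E$ for every $p$ allowed by~\eqref{eq: pq}. If $E=\varnothing$, it suffices to let $\lm_j\to\infty$. Otherwise, take $\lm_j=e_j+1/j$, where the pairs $(p_j,e_j)$ run infinitely often through all allowed degrees and all points of a countable dense subset of $E$.

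Part (1) was established in Section~\ref{sec: construction}, and the kernels vanish by Lemma~\ref{lem: esa}. Let $1\leq l\leq n-2$. By Theorem~\ref{thm: coexact}, the essential spectrum of $\lapco l$ is $E$ if $2\leq l\leq n-3$ and $2l\neq n-1$, and is empty otherwise. For $n\geq6$ and $2\leq k\leq n-2$, at least one of $l=k-1$ and $l=k$ is of the first kind. Part (2) now follows from~\eqref{eq: hodge}.\qed

\head{Proof of Theorem~\ref{thm: poincare weyl}.} (i) Use the sequence just chosen, and fix $p,q$ as in~\eqref{eq: pq}. Since $0\in E_p$, there is an infinite set $J$ of indices with $p_j=p$ and $\sum_{j\in J}\lm_j<\infty$. By~\eqref{eq: mode}, the orthogonal series of exact forms
\[
\alpha=\sum_{j\in J}dv_j,\qquad\alpha'=\sum_{j\in J}\sqrt{\lm_j}\,\star w_j
\]
converge in $L^2$. Their sums are closed, of degrees $p+1$ and $q+1$.

Suppose that $\alpha=d\beta$ near $o$, with $\beta\in L^2$. For large $j\in J$,
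\[
\lm_j=\inn{dv_j}{\sigma_j}=\inn\alpha{\sigma_j}=\lm_j\inn\beta{w_j},
\]
which contradicts Bessel's inequality. Suppose instead that $\alpha'=d\beta$ near $o$, with $\beta\in L^2$. For large $j\in J$,
\[
\sqrt{\lm_j}=\Big|\int v_j\wedge\alpha'\Big|=\Big|\int dv_j\wedge\beta\Big|\leq\sqrt{2\lm_j}\,\nrm\beta_{L^2(\operatorname{supp}v_j)}.
\]
This is again impossible, because the supports are disjoint. As $p$ varies, $p+1$ and $q+1$ cover all the stated degrees.

(ii) Take $p_j=n-3$ and $\lm_j=\Lambda_j/8$ for all $j$. Then every $E_k$ is empty, so $X$ satisfies Theorem~\ref{thm: main} with $E=\varnothing$. For $\phi=\sum_{i\leq j}c_i\Pi v_i$ with $\sum c_i^2=1$, the bounds~\eqref{eq: mode} give
\[
\nrm{d\phi}^2\leq2\lm_j,\qquad\nrm\phi\geq1-\sum_i\vartheta_i\geq\tfrac12.
\]
By the min-max principle, the $j^{\text{th}}$ eigenvalue of $\lapco{n-3}$ is at most $8\lm_j=\Lambda_j$. By~\eqref{eq: hodge}, this operator is unitarily equivalent to a direct summand of $\Delta^{(2)}$, and the claim follows.\qed

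\section*{Appendix: Construction of the neck}
Here we prove Lemma~\ref{lem: neck}. By Moser's theorem, after pulling back by an isotopy we may assume that the volume form of $\gamma_\tau$ does not depend on $\tau$. Fix $\nu<\nu_1<\nu_0<1$. For large $\ell$, consider
\[
g=e^{2\psi(t)}\big(dt^2+\gamma_{t/\ell}\big),\qquad t\in[0,\ell],\qquad\psi'(t)=\nu_0-(\nu_0-\nu_1)\frac t\ell.
\]
The tensor $A=\frac12\partial_t\gamma_{t/\ell}$ is trace-free. It is $O(\ell^{-1})$, as are its spatial derivatives, and $\partial_tA=O(\ell^{-2})$. By the Gauss, Codazzi and Riccati equations, the Ricci tensor of $\hat g=dt^2+\gamma_{t/\ell}$ has $tt$-component $-|A|^2$, mixed components $O(\ell^{-1})$, and tangential part $\Ric_\gamma+O(\ell^{-2})$. We have $\hat\nabla^2\psi=\psi''dt^2+\psi'A$, whose trace is $\psi''$. The formula for a conformal change in dimension $m+1$ therefore reads
\[
\Ric_g=\Ric_{\hat g}-(m-1)\big(\hat\nabla^2\psi-\psi'^2dt^2\big)-\big(\psi''+(m-1)\psi'^2\big)\hat g.
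\]
For a tangential $\gamma$-unit vector $\xi$, this gives
\begin{align*}
\Ric_g(\partial_t,\partial_t)&=m(\nu_0-\nu_1)\ell^{-1}+O(\ell^{-2}),\\
\Ric_g(\partial_t,\xi)&=O(\ell^{-1}),\\
\Ric_g(\xi,\xi)&=\Ric_\gamma(\xi,\xi)-(m-1)\psi'^2+O(\ell^{-1}).
\end{align*}
For large $\ell$, the last expression has a positive lower bound independent of $\ell$. The product of the diagonal terms is then at least a positive multiple of $\ell^{-1}$, whereas the square of the mixed term is $O(\ell^{-2})$. Hence $\Ric_g>0$ for large $\ell$.

The slice at $t$ has metric $e^{2\psi}\gamma_{t/\ell}$, and principal curvatures $e^{-\psi}(\psi'+O(\ell^{-1}))$ in the direction of increasing $t$. Since $\nu_0<1$, the boundary $t=0$ is a $\gamma_0$-socket. Since $\nu_1>\nu$, the boundary $t=\ell$ is a $\nu^2\gamma_1$-plug.\qed

\end{document}
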